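# The bounded cohomology of π₁(M) is a direct summand of that of the volume-preserving transformation groups of M

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brandenbursky and Marcinkowski defined a transfer $\Gamma_b$ from the bounded cohomology of $\pi_1(M)$ to that of the groups of volume-preserving homeomorphisms and diffeomorphisms of $M$. We prove that if $\dim M\neq4$, then $\Gamma_b$ has a bounded left inverse in every degree, with no hypothesis on $\pi_1(M)$. In every dimension, including four, a class with nonzero image in $H^*(M;\mathbb R)$ transfers to a class of positive seminorm. This answers their question on volume classes of negatively curved manifolds. In dimensions other than two and four, the transfer also embeds the free graded-commutative algebra on the positive-degree reduced bounded cohomology of $\pi_1(M)$.

## 1. Introduction

Let $M$ be a connected smooth manifold without boundary, of dimension $n\ge2$. It need not be compact or orientable. A *volume* is a smooth positive density, and $\mu$ is a volume on $M$ of total mass $1$. The groups $\mathrm{Diff}_0(M,\mu)$ and $\mathrm{Homeo}_0(M,\mu)$ consist of the time-one maps of compactly supported $\mu$-preserving isotopies, smooth and continuous respectively. Throughout, $\mathcal T$ is any group with
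$$\mathrm{Diff}_0(M,\mu)\le\mathcal T\le\mathrm{Homeo}_0(M,\mu).$$

Put $\pi=\pi_1(M)$ and $\bar\pi=\pi/Z(\pi)$. All groups are discrete and all coefficients are real. We write $\overline H_b$ for bounded cohomology modulo classes of seminorm zero, and $EH_b$, $\overline{EH}_b$ for the exact parts.

Extending constructions of Gambaudo–Ghys and Polterovich, Brandenbursky and Marcinkowski [BM1] defined a map of norm at most one,
$$\Gamma_b\colon H_b^k(\pi)=H_b^k(\bar\pi)\longrightarrow H_b^k(\mathcal T).$$

### Previous results

The main theorem of [BM1] says that $\overline{EH}{}_b^k(\mathcal T)$ contains a linear copy of $\overline{EH}{}_b^k(F_2)$ in two cases: when $\pi$ surjects onto $F_2$, and when $\bar\pi$ contains a hyperbolically embedded product of $F_2$ with a finite group. It also holds for symplectomorphism groups.

Kimura [Ki] treated the remaining compact oriented surfaces using braid groups. Nitsche [Ni] used products of transferred classes to get infinite-dimensionality in even degrees. Brandenbursky [B] recently obtained infinite-dimensionality in all degrees $k\ge2$, for closed oriented surfaces and, under similar hypotheses on $\pi$, in higher dimensions. These results concern reduced bounded cohomology, and they detect classes on free groups and their products. It remains unknown whether $H_b^k(F_2)\ne0$ for any $k\ge4$.

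In [BM1] it is asked whether $\Gamma_b$ is nonzero on the volume class of a closed negatively curved manifold. This was proved in [BM2] for hyperbolic surfaces and certain hyperbolic $3$-manifolds.

Nosaka [No] recently studied the image of this class in ordinary cohomology. His results give nontriviality for closed oriented real hyperbolic manifolds of dimension $n\ge3$, except for rational homology spheres with $4\mid n$. He also showed that the ordinary class on $\mathrm{Diff}_0(M,\mu)$ *vanishes* for a negatively curved manifold that has a nonzero rational Pontryagin class or is a rational homology sphere of even dimension. So ordinary cohomology cannot settle the question in general.

### New results

**Theorem A.** *Let $n\ne4$. For every $k\ge1$ there is a linear map $R\colon H_b^k(\mathcal T)\to H_b^k(\pi)$ with*
$$R\circ\Gamma_b=\mathrm{id},\qquad\|R\|\le\kappa_k,$$
*where $\kappa_k$ depends only on $k$. If $n\le3$, one can take $\|R\|\le1$, so that $\Gamma_b$ is isometric.*

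Thus all of $H_b^k(\pi)$ is a direct summand of $H_b^k(\mathcal T)$, and
$$\kappa_k^{-1}\|\alpha\|\le\|\Gamma_b\alpha\|\le\|\alpha\|.$$
In particular, $\Gamma_b$ is also injective on $\overline H{}_b^k(\pi)$ and on $\overline{EH}{}_b^k(\bar\pi)$.

The theorem covers classes of seminorm zero as well. For example, if $n\ne4$ and $\pi$ is acylindrically hyperbolic, it shows together with [FFPS] that $H_b^3(\mathcal T)$ has an infinite-dimensional subspace of seminorm zero.

*Linnell's class* $\mathcal C$ is the smallest class of groups that contains the free groups and is closed under directed unions and under extensions with elementary amenable quotient.

**Theorem B.** *Let $n\ge2$ be arbitrary, and let $k\ge1$.*

1. *For every homomorphism $j\colon\Lambda\to\pi$ with $\Lambda\in\mathcal C$, there is a linear map $R_j\colon H_b^k(\mathcal T)\to H_b^k(\Lambda)$ with $R_j\circ\Gamma_b=j^*$ and $\|R_j\|\le1$.*
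2. *If $\alpha\in H_b^k(\pi)$ has nonzero image in $H^k(M;\mathbb R)$, then $\|\Gamma_b\alpha\|>0$.*

The case $\Lambda=F_2$ of (1) strengthens the detection statement on which [BM1] rests, for volume-preserving groups in every dimension. Part (2) immediately answers the question of [BM1].

**Corollary C.** *Let $M$ be closed and oriented, and let $\alpha\in H_b^n(\pi)$ represent the class of a volume form. Then $\|\Gamma_b\alpha\|>0$. In particular, this holds for the bounded volume class of every closed oriented negatively curved manifold.*

**Theorem D.** *Let $n=3$ or $n\ge5$. Then $\Gamma_b$ extends to an injective algebra homomorphism*
$$\mathrm{Sym}\big(\overline H{}_b^{>0}(\pi)\big)\longrightarrow\overline H{}_b^*(\mathcal T),$$
*where $\mathrm{Sym}$ denotes the free graded-commutative algebra.*

We do not prove injectivity on all classes when $n=4$, or isometry when $n\ge5$. Symplectomorphism groups are covered only when $n=2$.

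### Method

Consider the diffeomorphisms that are the identity near a point $z$ and preserve an arbitrary volume on an open set not containing $z$. The track of $z$ under an isotopy defines a homomorphism $p$ to $\bar\pi$. By concentrating $\mu$ near $z$, we show that $p^*$ factors through $\Gamma_b$ (§3). The gain is that the auxiliary volume may be *infinite*. For infinite volumes on a punctured collar of a hypersurface, the kernel of $p$ turns out to be boundedly acyclic (§6). When $n\ge5$, some hypersurface has the same fundamental group as $M$.

Pushing discs that carry almost all of the measure goes back to Ishida and is used in [Ki]. The acyclicity proof follows the method of generic germs of Monod–Nariman [MN]. Zhou [Z] used germs along arcs for full diffeomorphism groups of certain punctured products. Our displacement lemma is a variant of the criterion of [CFLM] and rests on Monod's theorem [Mo]. The use of disjoint supports and cross products in Theorem D follows [L, Ni, B].

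## 2. Preliminaries

### 2.1. Bounded cohomology

We use left-invariant homogeneous cochains, $C_b^k(G)=\ell^\infty(G^{k+1})^G$. We need three standard facts.

* An epimorphism with amenable kernel induces an isometric isomorphism on $H_b^*$ [G].
* Restriction to a finite-index subgroup has a left inverse of norm at most one, given by averaging.
* If $S\le G$, then restriction $\ell^\infty(G^{\bullet+1})^S\to C_b^\bullet(S)$ induces an isometric isomorphism in cohomology. More precisely, let $r\colon G\to S$ be an $S$-equivariant retraction. For every $k$-cocycle $c$, the prism operator gives
$$c-r^*(c|_S)=\delta b,\qquad\|b\|\le k\|c\|.\tag{1}$$

### 2.2. The transfer

We use Nitsche's description [Ni] of $\Gamma_b$. Let $\hat M\to M$ be the regular cover with deck group $\bar\pi$.

An isotopy from the identity to $f$ gives a lift of $f$ to the universal cover that commutes with $\pi$. Two such lifts differ by an element of $Z(\pi)$. Hence $f$ has a canonical $\bar\pi$-equivariant lift $\hat f$ to $\hat M$, and $f\mapsto\hat f$ is a homomorphism.

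Choose an equivariant Borel map $\chi\colon\hat M\to\bar\pi$. Then $\Gamma_b$ is induced by
$$\Gamma_{\mu,\chi}(c)(f_0,\dots,f_k)=\int_M c\big(\chi(\hat f_0^{-1}\hat x),\dots,\chi(\hat f_k^{-1}\hat x)\big)\,d\mu(x),$$
where $\hat x$ is any lift of $x$. If $\chi'$ is another choice and $c$ is a $k$-cocycle, then
$$\Gamma_{\mu,\chi'}(c)-\Gamma_{\mu,\chi}(c)=\delta b,\qquad\|b\|\le k\|c\|.\tag{2}$$
Indeed, writing $x_i=\hat f_i^{-1}\hat x$, one takes
$$b(f_0,\dots,f_{k-1})=\sum_{i=0}^{k-1}(-1)^i\int_M c(\chi x_0,\dots,\chi x_i,\chi'x_i,\dots,\chi'x_{k-1})\,d\mu(x).$$

### 2.3. Moser's theorem

For a manifold $U$ without boundary, let $D(U)$ be the group of diffeomorphisms joined to the identity by a compactly supported smooth isotopy. For a volume $\nu$ on $U$, possibly of infinite mass, let $D(U,\nu)\le D(U)$ be the subgroup preserving $\nu$.

We use Moser's theorem [Mos] in its compactly supported form. *If $U$ is connected, the volumes $\nu_0,\nu_1$ agree outside a compact set, and $\int(\nu_1-\nu_0)=0$, then $\psi^*\nu_1=\nu_0$ for some $\psi\in D(U)$.* The version with parameters gives $D(M,\mu)=\mathrm{Diff}_0(M,\mu)$.

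**Lemma 1.** *Let $C\subset U$ be closed with $U\setminus C$ connected. If $f\in D(U)$ satisfies $f^*\nu=\nu$ near $C$, then some element of $D(U,\nu)$ agrees with $f$ near $C$.*

*Proof.* The density $f^*\nu-\nu$ has integral zero and compact support in $U\setminus C$. Choose $\psi\in D(U\setminus C)$ with $\psi^*f^*\nu=\nu$, and take $f\psi$. ∎

### 2.4. Disc-pushing groups

Let $V$ be a connected noncompact $n$-manifold without boundary, and let $z=(z_1,\dots,z_m)$ be distinct points of $V$. Let $\nu$ be a volume on $W=V\setminus z$; it need not extend to $V$. Define
$$P(V,z,\nu)=\{f\in D(V): f=\mathrm{id}\text{ near each }z_j,\ f^*\nu=\nu\}.$$

The tracks of the $z_j$ define a homomorphism
$$p=(p_1,\dots,p_m)\colon P(V,z,\nu)\to\pi_1(V)^m.$$
Explicitly, fix lifts $\tilde z_j$ to the universal cover, lift a compactly supported isotopy from the identity to $f$, and set $\tilde f^{-1}(\tilde z_j)=p_j(f)\tilde z_j$. The lift $\tilde f$ does not depend on the isotopy, because it is the identity over the complement of a compact set.

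**Lemma 2.**

1. *If $m=1$, the image of $p$ is the subgroup $\pi_1^+(V)$ of orientation-preserving loops.*
2. *If $n\ge3$, then $D(W,\nu)$ is normal in $P(V,z,\nu)$ and has finite index in $\ker p$.*

*Proof.* (1) The isotopy carries a frame along the track and returns it to itself, so the track preserves orientation. Conversely, a small ball can be pushed along any orientation-preserving loop so that it returns by the identity. Moser's theorem on $W$ makes the resulting map $\nu$-preserving without changing the track.

(2) The group $D(W,\nu)$ is the kernel of $P(V,z,\nu)\to\pi_0\mathrm{Diff}_c(W)$, and it lies in $\ker p$. Let $\mathrm{Fr}$ be the space of $m$-tuples of frames at distinct points of $V$. Isotopy extension gives the usual disc-pushing map $\pi_1(\mathrm{Fr})\to\pi_0\mathrm{Diff}_c(W)$. It sends the loop of frames traced by an isotopy from the identity to $f$ to the class of $f$.

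Since $n\ge3$, the configuration space of $m$ ordered points in $V$ has fundamental group $\pi_1(V)^m$. So if $p(f)=1$, the loop of frames comes from $\pi_1(\mathrm{GL}_n^+(\mathbb R)^m)=(\mathbb Z/2)^m$. The index is therefore at most $2^m$. ∎

## 3. Concentrating the measure

Let $z_1,\dots,z_m\in M$ be distinct, let $W\subset M\setminus\{z_1,\dots,z_m\}$ be open, and let $\nu$ be *any* volume on $W$. Let $H\le D(M)$ be a subgroup whose elements have compact support in $W$ and preserve $\nu$. Fix lifts $\hat z_j\in\hat M$, and define homomorphisms $p_j\colon H\to\bar\pi$ by
$$\hat f^{-1}(\hat z_j)=p_j(f)\hat z_j.$$
Changing the lifts conjugates these homomorphisms, which has no effect in cohomology. If $H=P(V,z,\nu)$ with $V\subset M$ open, they are the maps of §2.4 followed by $\pi_1(V)\to\bar\pi$.

**Proposition 3.** *There is an algebra homomorphism $J\colon H_b^*(\mathcal T)\to H_b^*(H)$, of norm at most one in each degree, such that*
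$$J(\Gamma_b\alpha)=\frac1m\sum_{j=1}^m p_j^*\alpha\qquad\text{for all }\alpha\in H_b^*(\bar\pi).$$

*Proof.* Choose compact sets $C_1\subset C_2\subset\cdots\subset W$ whose interiors cover $W$. Let $H_i\le H$ consist of the elements supported in $C_i$, so that $H=\bigcup_iH_i$. For each $i$, choose disjoint closed balls $B_{ij}$ around the $z_j$ that miss $C_i$.

There is a volume $\mu_i$ on $M$ of mass $1$ such that

* $\mu_i=\mu$ outside a compact set;
* $\mu_i$ is a constant multiple of $\nu$ near $C_i$;
* $\mu_i(B_{ij})\ge(1-1/i)/m$ for all $j$.

To construct it, first satisfy the first two conditions with a volume of total mass less than $1/i$. Then add bumps of equal mass inside the balls.

By Moser's theorem, $\psi_i^*\mu=\mu_i$ for some $\psi_i\in D(M)$. The group $H_i$ preserves $\mu_i$, so $\rho_i(f)=\psi_if\psi_i^{-1}$ defines a homomorphism $\rho_i\colon H_i\to D(M,\mu)\le\mathcal T$.

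Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. For $u\in C_b^k(\mathcal T)$ put
$$(Ju)(f_0,\dots,f_k)=\lim_{i\to\omega}u(\rho_if_0,\dots,\rho_if_k).$$
This is a cochain map of norm at most one, and it preserves cup products.

Let $c\in C_b^k(\bar\pi)$ be a cocycle. A change of variables gives
$$\rho_i^*\Gamma_{\mu,\chi}(c)=\Gamma_{\mu_i,\chi\circ\hat\psi_i}(c)|_{H_i}.$$
Let $\hat B_{ij}$ be the lift of $B_{ij}$ containing $\hat z_j$. Choose an equivariant Borel map $\chi_i$ that equals $1$ on every $\hat B_{ij}$. By (2), on $H_i$ we have
$$\rho_i^*\Gamma_{\mu,\chi}(c)=\Gamma_{\mu_i,\chi_i}(c)+\delta b_i,\qquad\|b_i\|\le k\|c\|.$$

Every $f\in H_i$ fixes $B_{ij}$ pointwise, so $\chi_i(\hat f^{-1}\hat x)=p_j(f)$ for all $\hat x\in\hat B_{ij}$. Hence, on $H_i$,
$$\Big\|\Gamma_{\mu_i,\chi_i}(c)-\frac1m\sum_jp_j^*c\Big\|\le\frac{2\|c\|}{i}.$$
The $b_i$ are uniformly bounded, so their pointwise $\omega$-limit is a cochain $b\in C_b^{k-1}(H)$. It satisfies $J\Gamma_{\mu,\chi}(c)=\frac1m\sum_jp_j^*c+\delta b$. ∎

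## 4. Linnell's class and dimensions two and three

**Lemma 4.** *If $p\colon H\to\Lambda$ is an epimorphism and $\Lambda\in\mathcal C$, then $p^*\colon H_b^k(\Lambda)\to H_b^k(H)$ has a left inverse of norm at most one.*

*Proof.* Call $\Lambda$ *good* if, for every epimorphism $p\colon H\to\Lambda$, there are linear maps $s\colon C_b^k(H)\to C_b^k(\Lambda)$, $k\ge0$, of norm at most one that commute with each coface map and satisfy $sp^*=\mathrm{id}$. It suffices to show that all groups in $\mathcal C$ are good.

Free groups are good: pull back along a homomorphic section. A directed union of good groups $\Lambda_i$ is good: take the pointwise limit of the maps for $p^{-1}(\Lambda_i)\to\Lambda_i$ along an ultrafilter containing all tails of the index set.

Suppose that $\Lambda'\triangleleft\Lambda$ is good and $\Lambda/\Lambda'$ is amenable. Let $s'$ be the family of maps for $H'=p^{-1}(\Lambda')\to\Lambda'$. Write $g=\lambda(g)r(g)$, where $\lambda(g)\in\Lambda'$ and $r(g)$ is a fixed representative of $\Lambda'g$. Fix lifts $\tilde r(g)\in H$ of the representatives.

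For $c\in C_b^k(H)$ and $\mathbf g=(g_0,\dots,g_k)\in\Lambda^{k+1}$, define $c_{\mathbf g}\in C_b^k(H')$ and a function $\tilde sc$ by
$$c_{\mathbf g}(h_0,\dots,h_k)=c\big(h_0\tilde r(g_0),\dots,h_k\tilde r(g_k)\big),$$
$$(\tilde sc)(\mathbf g)=(s'c_{\mathbf g})\big(\lambda(g_0),\dots,\lambda(g_k)\big).$$
Then $\tilde sc$ is $\Lambda'$-invariant. The map $\tilde s$ has norm at most one, commutes with cofaces, and satisfies $\tilde sp^*=\mathrm{id}$.

Define $(sc)(\mathbf g)$ by applying a fixed right-invariant mean on $\Lambda/\Lambda'$ to the function $\Lambda'g\mapsto(\tilde sc)(gg_0,\dots,gg_k)$. This makes $sc$ invariant under $\Lambda$ and preserves the other properties. ∎

**Proof of Theorem B(1).** Let $\pi^+\le\pi$ be the orientation-preserving subgroup. Put $\Lambda^+=j^{-1}(\pi^+)$. This subgroup has index at most two, and it lies in $\mathcal C$ because $\mathcal C$ is closed under subgroups [KL, §3].

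Let $V$ be $M$ with a point removed, choose $z\in V$, and put $H=P(V,z,\mu)$. By Lemma 2(1), the track map gives an epimorphism $p\colon H\to\pi^+$. So the group
$$H'=\{(f,\lambda)\in H\times\Lambda^+:p(f)=j(\lambda)\}$$
surjects onto $\Lambda^+$. Let $R_j$ be the composite
$$H_b^k(\mathcal T)\xrightarrow{J}H_b^k(H)\to H_b^k(H')\to H_b^k(\Lambda^+)\to H_b^k(\Lambda).$$
The last three arrows are pullback, the map of Lemma 4, and averaging. All four arrows have norm at most one. By Proposition 3, the image of $\Gamma_b\alpha$ in $H_b^k(H')$ is the pullback of $j^*\alpha|_{\Lambda^+}$. Hence $R_j\Gamma_b\alpha=j^*\alpha$. ∎

**Proof of Theorem A for $n\le3$.** A surface group is finite, free, or free-by-$\mathbb Z$, so it lies in $\mathcal C$. The fundamental group of every connected $3$-manifold lies in $\mathcal C$, by Kielak–Linton [KL, Theorem 1.4]. Apply Theorem B(1) with $j=\mathrm{id}$. ∎

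## 5. Tools for bounded acyclicity

Let $K=(K_q)_{q\ge1}$ be a sequence of constants. A group $S$ is *$K$-acyclic* if every cocycle $c\in C_b^q(S)$ with $q\ge1$ has a primitive of norm at most $K_q\|c\|$.

Say that $S$ has *property (D)* if, for every finite $A\subset S$ and every $L\in\mathbb N$, there is $t\in S$ such that $t^jAt^{-j}$ commutes elementwise with $A$ for $1\le j\le L$.

**Lemma 5.** *There is a sequence $K$ such that every group with property (D) is $K$-acyclic.*

*Proof.* Monod [Mo] proved that $H_b^q(S\wr\mathbb Z)=0$ for every group $S$ and every $q\ge1$, where $S\wr\mathbb Z=(\bigoplus_{\mathbb Z}S)\rtimes\mathbb Z$.

Let $S$ have (D). Choose an ultrafilter containing all tails of the directed set of pairs $(A,L)$, and let $S^*$ be the corresponding ultrapower of $S$. The elements supplied by (D) define $t\in S^*$. The conjugates $t^jSt^{-j}$, $j\in\mathbb Z$, of the diagonal subgroup commute pairwise. So the diagonal inclusion factors as $S\to S\wr\mathbb Z\to S^*$.

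Every bounded cocycle on $S$ extends to $S^*$ by taking ultralimits. Thus $H_b^q(S^*)\to H_b^q(S)$ is surjective and factors through zero. Hence $H_b^q(S)=0$, and the open mapping theorem gives a constant for $S$ in each degree.

Suppose that in some degree the optimal constants were unbounded along a sequence of groups $S_i$ with (D). The direct sum $\bigoplus_iS_i$ has (D), so it has a finite constant. Each $S_i$ is a retract of the sum and inherits that constant, a contradiction. ∎

**Lemma 6.** *Let $Y$ be a connected noncompact manifold without boundary, and let $\nu$ be a volume of infinite mass on $U=Y\times\mathbb R$. For every compact $C\subset U$ and every $L$, there is $t\in D(U,\nu)$ with $t^j(C)\cap C=\emptyset$ for $1\le j\le L$.*

*Proof.* We may assume that $C=Y_0\times[-r,r]$ with $Y_0$ compact and $r>0$. Let $\tau$ be translation by $3r$, and put $C_j=\tau^j(C)$.

The complement of any finite union of the $C_j$ is connected. Indeed, it is a union of vertical lines $\{y\}\times\mathbb R$ with $y\notin Y_0$ and of horizontal slices $Y\times\{s\}$, and each such line meets each such slice.

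Choose a volume $\nu'$ that equals $\tau^j_*\nu$ near $C_j$ for $0\le j\le L$ and equals $\nu$ outside a compact set. Since $\nu$ has infinite mass outside every compact set, we can add or remove mass away from the $C_j$ to arrange $\int(\nu'-\nu)=0$. Moser's theorem gives $\psi\in D(U\setminus C)$ with $\psi^*\nu'=\nu$.

Cutting off the vertical vector field gives an element of $D(U)$ equal to $\tau$ near $C_0\cup\dots\cup C_{L-1}$. It preserves $\nu'$ there. By Lemma 1, we may replace it by $t'\in D(U,\nu')$. Then $t=\psi^{-1}t'\psi$ preserves $\nu$, and $t^j(C)=\psi^{-1}(C_j)$ is disjoint from $C=\psi^{-1}(C_0)$. ∎

The next lemma is a quantitative form of a standard argument; compare [MN].

**Lemma 7.** *Let $G$ act on a semi-simplicial set $X$ with $K$-acyclic simplex stabilizers. Suppose that the augmented complex $\ell^\infty(X_\bullet)$ has a contracting homotopy of norm at most one.*

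1. *There is an isomorphism $H^k(\ell^\infty(X_\bullet)^G)\cong H_b^k(G)$, natural in $X$. Its norm and the norm of its inverse are bounded in terms of $k$ and $K$.*
2. *If the augmented complex $\ell^\infty(X_\bullet)^G$ also has a contracting homotopy of norm at most one, then $G$ is $K'$-acyclic, where $K'$ depends only on $K$.*

*Proof.* Consider the double complex $E^{a,b}=\ell^\infty(G^{a+1}\times X_b)^G$ for $a,b\ge0$. It is augmented along its two edges by $C_b^\bullet(G)$ and $\ell^\infty(X_\bullet)^G$.

For fixed $a$, normalizing the first group coordinate identifies the augmented complex with $\ell^\infty(G^a;\ell^\infty(X_\bullet))$. This is exact, with primitives of no larger norm.

For fixed $b$, the augmented complex is the $\ell^\infty$-product of the augmented complexes $\ell^\infty(G^{\bullet+1})^{G_x}$, where $x$ runs over orbit representatives in $X_b$. By (1), it is exact, and in degree $a\ge1$ primitives increase norms by a factor of at most $K_a+a$.

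Let $\iota$ be either edge inclusion into the total complex. The usual staircase argument gives the following.

* Every total cocycle $u$ equals $\iota c+\delta v$ for an edge cocycle $c$, with $\|c\|,\|v\|\le C\|u\|$.
* If $\iota c=\delta v$, then $c=\delta v'$ in the edge complex, with $\|v'\|\le C\|v\|$.

In degree $k$ the staircase has at most $k+1$ steps, each choosing one primitive as above. So $C$ depends only on $k$ and $K$. These two statements, applied to both edges, prove both assertions. ∎

**Corollary 8.** *If $N\triangleleft G$ is $K$-acyclic, then the pullback $H_b^k(G/N)\to H_b^k(G)$ is an isomorphism whose inverse has norm bounded in terms of $k$ and $K$.*

*Proof.* Apply Lemma 7(1) to $(G/N)^{\bullet+1}$ and to $G^{\bullet+1}$, and use naturality for the projection between them. ∎

## 6. Disc-pushing groups of infinite volume

**Theorem 9.** *Let $n\ge4$, and let $\Sigma$ be a connected $(n-1)$-manifold with nonempty boundary, not necessarily compact. Let $V$ be the interior of $\Sigma\times[0,1]$. Let $z$ consist of $m\ge1$ points of $V$, and let $\nu$ be a volume of infinite mass on $W=V\setminus z$.*

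*Then $D(W,\nu)$ is $K'$-acyclic for a universal sequence $K'$. Moreover, whenever $D(W,\nu)\le G\le P(V,z,\nu)$, the map*
$$p^*\colon H_b^k(p(G))\to H_b^k(G)$$
*is an isomorphism whose inverse has norm at most a constant $\kappa_k\ge1$ depending only on $k$.*

*Proof.* Put $N=D(W,\nu)$. By Lemma 2(2), the map $G/N\to p(G)$ has finite kernel. So the second assertion follows from the first and Corollary 8. We prove the first by letting $N$ act on germs along arcs.

**Step 1: standard arcs.** Write $I=[0,1]$, and smooth corners throughout. Form the boundary connected sum of $\Sigma\times I$ with $m$ copies of $S^{n-1}\times I$, each attached to $\Sigma\times I$ along a disc $\Delta\times\{1\}$. Capping off the spheres $S^{n-1}\times\{0\}$ gives back $\Sigma\times I$. So we may identify the interior of this sum with $W$.

Choose distinct points $y_\theta\in S^{n-1}\setminus\Delta$ for $\theta\in\mathbb N$. Let $a_\theta\subset W$ be the union of the $m$ copies of $\{y_\theta\}\times(0,1)$. The $a_\theta$ are pairwise disjoint, properly embedded $1$-manifolds. For a finite nonempty set $\Theta\subset\mathbb N$, put $a_\Theta=\bigcup_{\theta\in\Theta}a_\theta$. We claim that
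$$W\setminus a_\Theta\cong Y\times\mathbb R\quad\text{with $Y$ connected and noncompact.}\tag{3}$$

Let $S_\Theta$ be $S^{n-1}$ with small open discs around the $y_\theta$, $\theta\in\Theta$, removed. Then $W\setminus a_\Theta$ is diffeomorphic to the interior of a boundary connected sum of $\Sigma\times I$ and $m$ copies of $S_\Theta\times I$.

If $Y_1,Y_2$ are connected with nonempty boundary, then each $\partial(Y_i\times I)$ is connected, being the double of $Y_i$. By the disc theorem, and using the reflection of $I$ if necessary, the gluing discs of a boundary connected sum can be moved to the form $(\text{disc in }\partial Y_i)\times I$, with a product gluing map. Hence
$$(Y_1\times I)\,\natural\,(Y_2\times I)\cong(Y_1\natural Y_2)\times I.$$
This proves (3), with $Y$ the interior of $\Sigma\natural S_\Theta\natural\cdots\natural S_\Theta$.

**Step 2: the complex.** A *vertex* is a pair $(\theta,[f])$, where $\theta\in\mathbb N$ and $[f]$ is the germ along $a_\theta$ of some $f\in N$. Its *label* is $\theta$ and its *core* is $f(a_\theta)$.

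Let $X_q$ be the set of $(q+1)$-tuples of vertices with strictly increasing labels and pairwise disjoint cores. Omitting entries makes $X$ a semi-simplicial set, on which $N$ acts by composition. For each finite nonempty $\Theta$, the germs of the identity form a *standard simplex* with label set $\Theta$.

**Step 3: $N$ is transitive on the simplices with a given label set.** Let a simplex be represented by $f_\theta\in N$, $\theta\in\Theta$. Choose compactly supported smooth isotopies $f_{\theta,s}$ of $W$ from the identity to $f_\theta$. Their traces
$$\{(f_{\theta,s}(x),s):x\in a_\theta,\ s\in I\}\subset W\times I$$
are properly embedded surfaces. They are pairwise disjoint at $s=0$, at $s=1$, and outside a compact set. Since $2+2<n+1$, a small compactly supported perturbation of the isotopies, fixed at $s=0,1$, makes the traces pairwise disjoint.

Multiply the generating vector field of each isotopy by a cutoff function equal to one near its trace, choosing the cutoffs with disjoint supports. Add these fields and integrate. The result is an element $g\in D(W)$ that agrees with $f_\theta$ near $a_\theta$ for every $\theta\in\Theta$.

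The map $g$ preserves $\nu$ near $a_\Theta$, and $W\setminus a_\Theta$ is connected. By Lemma 1 we may take $g\in N$. It then carries the standard simplex to the given one.

**Step 4: stabilizers.** The stabilizer of a standard simplex consists of the elements of $N$ that are the identity near $a_\Theta$. Each of them has compact support in $W\setminus a_\Theta$, and the stabilizer contains $D(W\setminus a_\Theta,\nu)$.

Since $\nu(W\setminus a_\Theta)=\infty$, Lemma 6 and (3) show that the stabilizer has property (D). By Step 3, so does every simplex stabilizer. They are therefore all $K$-acyclic for the sequence $K$ of Lemma 5.

**Step 5: contractions.** Given finitely many vertices, choose $\theta$ larger than all their labels. Outside a compact set their cores are standard, so they meet $a_\theta$ in a compact set.

Compactly supported $\nu$-divergence-free vector fields span every tangent space of $W$. Since $1+1<n$, parametric transversality gives a composition $f\in N$ of short-time flows of such fields for which $f(a_\theta)$ misses all the given cores.

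Consequently the sets $\{y:(x,y)\in X_1\}$, for $x\in X_0$, have the finite intersection property. Let $\omega$ be an ultrafilter on $X_0$ containing them. For $F\in\ell^\infty(X_q)$ put
$$(hF)(x_0,\dots,x_{q-1})=(-1)^q\lim_{y\to\omega}F(x_0,\dots,x_{q-1},y).$$
Then $\|h\|\le1$ and $\delta h+h\delta=\mathrm{id}$ on the augmented complex.

By Step 3, the quotient $N\backslash X$ consists of the strictly increasing tuples in $\mathbb N$. The same formula, with a nonprincipal ultrafilter on $\mathbb N$, contracts $\ell^\infty(X_\bullet)^N$. Lemma 7(2) completes the proof. ∎

**Proof of Theorem A for $n\ge5$.** Take the locally finite handle decomposition associated with a smooth triangulation of $M$. Let $M_2$ be the union of the handles of index at most two.

The manifold $M$ is obtained from $M_2$ by attaching handles of index at least three. Dually, $M_2$ is obtained from a collar of $\partial M_2$ by attaching handles of index at least $n-2\ge3$. Hence $\partial M_2$ is connected, and the inclusions induce isomorphisms
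$$\pi_1(\partial M_2)\cong\pi_1(M_2)\cong\pi.$$

Let $\Sigma$ be $\partial M_2$ with an open ball removed. The collar gives an open subset
$$V=\operatorname{int}\Sigma\times(0,1)\subset M,\qquad\pi_1(V)\xrightarrow{\ \cong\ }\pi.\tag{4}$$
Choose $z\in V$ and a volume $\nu$ of infinite mass on $V\setminus z$. Put $H=P(V,z,\nu)$, so that $p(H)=\pi^+$ by Lemma 2(1). Define $R$ as the composite
$$H_b^k(\mathcal T)\xrightarrow{J}H_b^k(H)\xrightarrow{(p^*)^{-1}}H_b^k(\pi^+)\xrightarrow{\text{average}}H_b^k(\pi).$$
Proposition 3 gives $R\Gamma_b=\mathrm{id}$, and Theorem 9 gives $\|R\|\le\kappa_k$. ∎

## 7. Dimension four: proof of Theorem B(2)

A class of seminorm zero vanishes on every cycle of $M$. So for $n\ne4$ the assertion follows from Theorem A.

For $n=4$, a set as in (4) need not exist. Instead we apply Theorem 9 in small balls and lift a cycle of $M$ one simplex at a time.

**Small simplices.** Let $c\in C_b^k(\bar\pi)$ represent $\alpha$. Consider the chain complex $B_q=\ell^1(\bar\pi\backslash\hat M^{q+1})$. The formula
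$$\hat c(x_0,\dots,x_k)=c(\chi x_0,\dots,\chi x_k)$$
defines a bounded cocycle on $B$. Let $v$ be the chain map sending a singular simplex of $M$ to the orbit of the vertex tuple of a lift. Then $\hat c\circ v$ represents the image of $\alpha$ in $H^k(M;\mathbb R)$. So there is a singular cycle $\zeta$ with $\hat c(v\zeta)\ne0$.

Fix a complete Riemannian metric. Choose $\eta>0$ such that $(k+1)\eta$ is smaller than the injectivity radius at every point of the image of $\zeta$. After subdivision, all simplices of $\zeta$ have diameter less than $\eta$. Let $\mathcal S$ be the finite set of these simplices and all their iterated faces.

For a $q$-simplex $\sigma\in\mathcal S$, let $U_\sigma$ be the open ball of radius $(q+1)\eta$ around its first vertex. Then $U_\sigma\cong\mathbb R^4$ contains the image of $\sigma$, and $U_\tau\subset U_\sigma$ for each face $\tau$ of $\sigma$.

Choose a finite set $Q\subset M$ that meets every $U_\sigma$ and contains no vertex of $\mathcal S$. Choose a volume $\nu$ on $M\setminus Q$ that gives infinite mass to every punctured neighbourhood of every point of $Q$.

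**Local complexes.** Let $U$ be $M$ or one of the $U_\sigma$, and put $G_U=D(U\setminus Q,\nu)$. Let $E_U$ be the set of germs at $0$ of embeddings $e\colon\mathbb R^4\to U\setminus Q$ that pull $\nu$ back to Lebesgue measure.

By the disc theorem and Lemma 1, $G_U$ has two orbits on $E_U$ if $U$ is orientable, distinguished by orientation, and one orbit otherwise. The stabilizer $G_{U,e}$ consists of the elements that are the identity near $e(0)$. Define
$$L_q(U)=\ell^1\big(G_U\backslash(G_U^{q+1}\times E_U)\big),$$
with the usual boundary operator in the group variables. Inclusions of open sets induce compatible chain maps.

The dual of $L(U)$ is the direct sum of the complexes $\ell^\infty(G_U^{\bullet+1})^{G_{U,e}}$ over orbit representatives $e$. By §2.1, restriction identifies its cohomology isometrically with
$$\bigoplus_eH_b^*(G_{U,e}),\tag{5}$$
equipped with the maximum seminorm.

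Suppose that $U=U_\sigma$. Put $z=(Q\cap U)\cup\{e(0)\}$ and $W=U\setminus z$. Then $\nu(W)=\infty$ and
$$D(W,\nu)\le G_{U,e}\le P(U,z,\nu).$$
Theorem 9, with $\Sigma$ a closed $3$-ball, shows that (5) vanishes in positive degrees.

It follows, as in [MM], that $L(U_\sigma)$ is exact in positive degrees. Indeed, all coboundary maps have closed range, hence so do all boundary maps. A positive-degree cycle that is not a boundary would then be detected by a bounded cocycle, by Hahn–Banach. This is impossible, because every such cocycle is a coboundary.

**Lifting the cycle.** We construct chains $\varphi(\sigma)\in L_{\dim\sigma}(U_\sigma)$, for $\sigma\in\mathcal S$, satisfying $\partial\varphi(\sigma)=\varphi(\partial\sigma)$ in $L(U_\sigma)$.

For a vertex $x$, choose germs $e_x^\pm$ centred at $x$ with opposite orientations, and put
$$\varphi(x)=\tfrac12\big([1;e_x^+]+[1;e_x^-]\big).$$
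For an edge $\sigma$, the chain $\varphi(\partial\sigma)$ is a boundary, because equally oriented germs in $U_\sigma$ lie in one orbit. In higher dimensions $\varphi(\partial\sigma)$ is a cycle of positive degree, so exactness supplies $\varphi(\sigma)$. We obtain a cycle $\varphi(\zeta)\in L_k(M)$.

Define a chain map $t\colon L(M)\to B$ of norm at most one by
$$t[f_0,\dots,f_q;e]=[\hat f_0^{-1}\hat x,\dots,\hat f_q^{-1}\hat x],$$
where $\hat x$ is a lift of $e(0)$.

Let $B(U_\sigma)\subset B$ be the closed subcomplex spanned by tuples lying in a single sheet over $U_\sigma$. It is isomorphic to $\ell^1(U_\sigma^{\bullet+1})$, so it is acyclic by coning. It contains $v(\sigma)$. It also contains $t\varphi(\sigma)$, because elements of $G_{U_\sigma}$ are isotopic to the identity within $U_\sigma$.

The maps $t\varphi$ and $v$ agree on vertices. By the acyclic carrier lemma, they are chain homotopic on the complex spanned by $\mathcal S$. Therefore
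$$(\hat c\circ t)(\varphi\zeta)=\hat c(v\zeta)\ne0.$$

**Conclusion.** The bounded cocycle $\hat c\circ t$ is nonzero on an $\ell^1$-cycle, so its class has positive seminorm. By (5) with $U=M$, its restriction to some stabilizer $H=G_{M,e}$ has positive seminorm.

Choose the lift $\hat x$ of $e(0)$ with $\chi(\hat x)=1$. The restriction is then exactly $p^*c$, where $p\colon H\to\bar\pi$ is the track homomorphism at $e(0)$. Apply Proposition 3 with $z_1=e(0)$ and $W=M\setminus(Q\cup\{z_1\})$. It gives
$$\|\Gamma_b\alpha\|\ge\|J\Gamma_b\alpha\|=\|p^*\alpha\|>0.\qquad∎$$

## 8. Products: proof of Theorem D

**Lemma 10.** *For any groups $A$ and $B$, the cross product*
$$\overline H{}_b^*(A)\otimes\overline H{}_b^*(B)\to\overline H{}_b^*(A\times B)$$
*is injective on the algebraic tensor product.*

*Proof.* The dual of the shuffle map is a degreewise bounded cochain map from $C_b^*(A\times B)$ to the total complex of $\ell^\infty(A^{\bullet+1}\times B^{\bullet+1})^{A\times B}$. The Eilenberg–Zilber homotopies are also degreewise bounded [L]. So this map sends the class of $u\times u'$ to that of $u\otimes u'$, up to sign.

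Let $\lambda$ and $\lambda'$ be bounded functionals on $C_b^a(A)$ and $C_b^b(B)$ that vanish on coboundaries. The formula
$$F\longmapsto\lambda\big(x\mapsto\lambda'(F^{a,b}(x,\cdot))\big)$$
defines a bounded functional on total cochains of degree $a+b$. It vanishes on total coboundaries. Its value on a tensor $u\otimes u'$ of bidegree $(a,b)$ is $\lambda(u)\lambda'(u')$.

By Hahn–Banach, such functionals can be chosen dual to any finite linearly independent families in $\overline H{}_b^a(A)$ and $\overline H{}_b^b(B)$. They therefore detect every nonzero tensor. ∎

**Proof of Theorem D.** Put $E=\overline H{}_b^{>0}(\pi)$. The cup product is graded-commutative, so $\Gamma_b$ extends to an algebra map $\Phi\colon\mathrm{Sym}(E)\to\overline H{}_b^*(\mathcal T)$. Let $u\in\mathrm{Sym}(E)$ be nonconstant, and let $u_m\ne0$ be its component of greatest word length $m$. We show that $\Phi(u)\ne0$.

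Choose disjoint connected noncompact open sets $V_1,\dots,V_m\subset M$ as follows.

* If $n\ge5$, cut the set (4) into $m$ parallel slabs.
* If $n=3$, put $m$ copies of the $1$-skeleton of a triangulation in general position and take disjoint neighbourhoods of them. Each $\pi_1(V_j)\to\pi$ is then onto.

Choose points $z_j\in V_j$ and volumes $\nu_j$ of infinite mass on $V_j\setminus z_j$. Put $H_j=P(V_j,z_j,\nu_j)$. By Theorem 9 if $n\ge5$, and by Lemma 4 if $n=3$, each $p_j^*\colon H_b^k(\pi)\to H_b^k(H_j)$ has a bounded left inverse. It is therefore injective on $E$.

Apply Proposition 3 to $H=H_1\times\dots\times H_m$. The map $J\Phi$ is the composite of the cross product with the algebra map
$$\Psi\colon\mathrm{Sym}(E)\to\bigotimes_{j=1}^m\overline H{}_b^*(H_j),\qquad\Psi(\alpha)=\frac1m\sum_j1\otimes\dots\otimes p_j^*\alpha\otimes\dots\otimes1.$$
By Lemma 10, it suffices to show that $\Psi(u)\ne0$.

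Project onto $\bigotimes_j\overline H{}_b^{>0}(H_j)$. Words of length less than $m$ go to zero. A word $\alpha_1\cdots\alpha_m$ of homogeneous elements goes to
$$m^{-m}\sum_{\sigma\in S_m}\pm\,p_1^*\alpha_{\sigma(1)}\otimes\dots\otimes p_m^*\alpha_{\sigma(m)},$$
with Koszul signs. Graded symmetrization $\mathrm{Sym}^m(E)\to E^{\otimes m}$ is injective over $\mathbb R$, and so is $p_1^*\otimes\dots\otimes p_m^*$. Since $u_m\ne0$, we get $\Psi(u)\ne0$. ∎
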